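\documentclass[12pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=black,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\her}{her}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[Single commutators and strict comparison]{Single commutators in $C^*$-algebras\\ with strict comparison}
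\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Single commutator, strict comparison, Jiang--Su algebra, reduced free group $C^*$-algebra}
\subjclass[2020]{Primary 46L05; Secondary 47B47}

\begin{abstract}
Let $\cA$ be a simple unital $C^*$-algebra that has a tracial state and strict comparison of positive elements by traces.
We show that an element $T$ on which all tracial states vanish can be written as $T=AB-BA$ with $\|A\|\|B\|\le K\|T\|$, where $K$ is a universal constant.
The algebra need not contain a nontrivial projection, and its trace simplex is arbitrary.
This determines the single commutators in the Jiang--Su algebra and in the reduced free group $C^*$-algebras, solving a problem raised by Cui and Ma.
\end{abstract}

\maketitle

\section{Introduction}

Every trace on an algebra vanishes on each \emph{commutator} $[A,B]=AB-BA$.
It is a classical question whether traces are the only obstruction to being a commutator and, if so, how large the two factors have to be.
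For complex matrices, the first part was answered by Shoda \cite{Shoda}.
Johnson, Ozawa, and Schechtman \cite{JOS} asked for a norm bound independent of the dimension, and such a bound was recently found by Shen, Wang, and Zhi \cite{SWZ}; see also Tran \cite{Tran}.
For type $\mathrm{II}_1$ factors, the first part was answered by Wen, Fang, and Yao \cite{WFY}, and Wang \cite{Wang} then obtained a uniform bound in all finite von Neumann algebras.

For $C^*$-algebras, most of the known results concern sums of commutators.
Following work of Fack \cite{Fack} and Marcoux \cite{Marcoux}, Ng and Robert \cite{NR} proved that seven commutators with controlled norms suffice in a pure $C^*$-algebra whose quasitraces are traces, and that three suffice in the unital case.
Some regularity is needed: Robert \cite{Robert} constructed a simple unital nuclear $C^*$-algebra with a unique tracial state in which not every element of trace zero is a finite sum of commutators.
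Cui and Ma \cite[Theorem 1.1]{CM} reached a single commutator in simple unital $C^*$-algebras that have real rank zero, strict comparison of projections, and either a unique trace or stable rank one.
Their theorem carries no norm estimate, and they left open the cases of the Jiang--Su algebra $\mathcal Z$ and the reduced free group $C^*$-algebras, which have no nontrivial projections.
Since then, Burgstaller \cite[Theorem A and Corollary A.1]{Burg} has shown that a \emph{self-adjoint} element of trace zero in $\mathcal Z$ is a self-commutator, so that a general element of trace zero in $\mathcal Z$ is a sum of two commutators.
For approximation by commutators in selfless $C^*$-algebras, see Ravnanger \cite{Rav}.
In this paper we treat arbitrary elements, dispense with projections, and obtain a universal norm bound.

Throughout, $\cA$ is a simple unital $C^*$-algebra with identity $I$, tracial state space $\cT(\cA)$, and set of commutators $\mathfrak c(\cA)=\{[A,B]\colon A,B\in\cA\}$.
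Traces are extended to $M_k(\cA)$ without normalization, and $d_\tau(X)=\lim_n\tau((X^*X)^{1/n})$.
When $\cT(\cA)$ is nonempty, we say that $\cA$ has \emph{strict comparison} if, for all $k$ and all positive $A,B\in M_k(\cA)$,
\begin{equation*}
 d_\tau(A)<d_\tau(B)~\text{for all}~\tau\in\cT(\cA)\Longrightarrow A\precsim B,
\end{equation*}
where $\precsim$ denotes Cuntz subequivalence.
Our main results are the following.

\begin{theorem}\label{thm main}
There is a universal constant $K$ with the following property.
Let $\cA$ be a simple unital $C^*$-algebra with nonempty $\cT(\cA)$ and strict comparison.
If $T\in\cA$ and $\tau(T)=0$ for all $\tau\in\cT(\cA)$, then there are $A,B\in\cA$ such that
\begin{equation*}
 T=[A,B],\qquad \|A\|\|B\|\le K\|T\|.
\end{equation*}
In particular, $\mathfrak c(\cA)=\bigcap_{\tau\in\cT(\cA)}\ker\tau$.
\end{theorem}

\begin{theorem}\label{thm rr0}
The conclusion of Theorem \ref{thm main} holds in every simple unital $C^*$-algebra $\cA$ with real rank zero and nonempty $\cT(\cA)$ such that $P\precsim Q$ whenever $P,Q\in\cA$ are projections with $\tau(P)<\tau(Q)$ for all $\tau\in\cT(\cA)$.
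\end{theorem}

Theorem \ref{thm rr0} is a special case of Theorem \ref{thm main}.
It removes the assumption of a unique trace or stable rank one from \cite[Theorem 1.1]{CM} and adds a norm bound.
Theorem \ref{thm main} also applies to $\mathcal Z$, and to every simple unital exact $\mathcal Z$-stable $C^*$-algebra with a tracial state, by R{\o}rdam \cite[Corollary 4.6]{Rordam}.
It applies to $C^*_r(\mathbb F_n)$, $n\ge2$, by Amrutam, Gao, Kunnawalkam Elayavalli, and Patchell \cite{AGKP}.
Thus both cases left open in \cite{CM} are settled.
We also recover the factor case of \cite{Wang} in type $\mathrm{II}_1$.
Robert's example shows that the comparison hypothesis cannot be omitted.
For matrix algebras, Theorem \ref{thm main} is the result of \cite{SWZ}, which we quote for that case only.

The proof has two parts.
We first solve $T=[A,B]$ with bounded factors, up to an error of arbitrarily small rank (Proposition \ref{prop rank}).
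This is done in the uniform tracial ultrapower.
It uses the block recursion of \cite{JOS} and a dichotomy between large and small trace norm of the kind used in \cite{SWZ,Tran,Wang}, which here has to be carried out for all traces at once.
We then remove the error by similarities of bounded norm.
This part develops the row operations of \cite[Lemmas 2.1 and 2.5]{CM}, with the partition of $I$ into projections replaced by a normal element whose spectrum lies in a union of seventeen segments.

\section{Proofs}

Until the proofs of the two theorems, $\cA$ is infinite-dimensional and satisfies the hypotheses of Theorem \ref{thm main}.
Relations involving $\tau$ are meant for all $\tau\in\cT(\cA)$.
We write $\her(D)=\overline{D\cA D}$ and $\rk X=\sup_\tau d_\tau(X)$.
Recall that $d_\tau$ is subadditive, that $d_\tau(X)=d_\tau(X^*)$, and that $d_\tau(X)\le d_\tau(Y)$ if $X\in\overline{\cA Y}$ or $X\in\overline{Y\cA}$.
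If $A\precsim B$ and $\eps>0$, then $(A-\eps)_+=Z^*Z$ for some $Z$ with $ZZ^*\in\her(B)$.

We begin with a form of Thiel's theorem on the density of ranks \cite{Thiel}, and include a short proof of the version we need.

\begin{lemma}\label{lem ranks}
For $B\in\cA_+$ and $\eps>0$, there is a positive contraction $X$ in some $M_k(\cA)$ such that
$\tau(B)-\eps\le\tau(X)\le d_\tau(X)\le\tau(B)$.
\end{lemma}

\begin{proof}
By Glimm's halving lemma, there is a nonzero $D\in\cA_+$ with $\rk D\le\eps$.
By simplicity, $I=\sum_iZ_i^*Z_i$ for finitely many $Z_i\in\overline{D\cA}$.
Then $A=\sum_iZ_iBZ_i^*$ satisfies $\tau(A)=\tau(B)$ and $\rk A\le\eps$.
Take $k\ge\|A\|$ and $X=\bigoplus_{j=1}^k\min\{(A-j)_+,1\}$.
Then $\tau(X)=\tau((A-1)_+)\ge\tau(A)-d_\tau(A)$.
Since at most $t$ positive integers are smaller than $t\ge0$, we also have $d_\tau(X)\le\tau(A)$.
\end{proof}

The next lemma is a case of the theorem of Ng and Robert.

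\begin{lemma}\label{lem seven}
Let $D\in\cA_+$, and let $T\in\her(D)$ satisfy $\tau(T)=0$ for all $\tau\in\cT(\cA)$.
Then $T=\sum_{j=1}^7[A_j,B_j]$ with $A_j,B_j\in\her(D)$ and $\|A_j\|\|B_j\|\le C\|T\|$, where $C$ is universal.
\end{lemma}

\begin{proof}
By \cite[Theorem 1.1]{NR}, such a decomposition exists for any element annihilated by all bounded traces of a pure $C^*$-algebra whose lower semicontinuous $2$-quasitraces are traces.
Here \emph{pure} means that the Cuntz semigroup is almost unperforated and almost divisible.
Strict comparison by traces gives almost unperforation and the condition on quasitraces \cite[Section 3]{NR}.
It also gives almost divisibility \cite{Thiel}.
Indeed, for a nonzero $A\in M_k(\cA)_+$ and $\eps>0$, Lemma \ref{lem ranks} provides $X$ with $d_\tau(X)$ uniformly close to $\tau(\min\{A/\eps,1\})/(n+\frac12)$, and then $X^{\oplus n}\precsim A$ and $(A-\eps)_+\precsim X^{\oplus(n+1)}$.
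For $D\ne0$, these properties pass to $\her(D)$, which is stably isomorphic to $\cA$.
Finally, write $I=\sum_iZ_i^*Z_i$ with $Z_i\in\overline{D\cA}$.
Each bounded trace $\sigma$ on $\her(D)$ extends to the trace $X\mapsto\sum_i\sigma(Z_iXZ_i^*)$ on $\cA$, so $\sigma(T)=0$.
\end{proof}

Fix a free ultrafilter $\omega$ on $\mathbb N$, and consider the uniform tracial ultrapower
\begin{equation*}
 \cM=\ell^\infty(\cA)\big/\big\{(X_n)\colon\lim_{n\to\omega}\sup_\tau\tau(X_n^*X_n)=0\big\}.
\end{equation*}
Let $\cT_\omega$ be the set of traces on $\cM$ of the form $(X_n)\mapsto\lim_\omega\tau_n(X_n)$ with $\tau_n\in\cT(\cA)$.
For $X\in\cM$, let $\wh X$ be the function $\sigma\mapsto\sigma(X)$ on $\cT_\omega$.
Then $\|X\|_2=\sup_{\sigma\in\cT_\omega}\sigma(X^*X)^{1/2}$ is a norm on $\cM$.
A \emph{partition} of a projection is a finite orthogonal decomposition into projections, some of which may be zero.

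We use Kirchberg's $\eps$-test \cite[Lemma 3.1]{KR} in the following form.
Consider finitely many unknowns in $\cM$ with prescribed norm bounds, and finitely many conditions $p=0$, $\wh p=0$, or $\re\wh p\ge0$, where each $p$ is a $*$-polynomial in the unknowns with coefficients in $\cM$.
If the conditions can be met up to arbitrarily small errors, in $\|\cdot\|_2$ and uniformly on $\cT_\omega$, then they can be met exactly.

The next two lemmas supply projections in $\cM$.
They are of a familiar type (compare \cite{Vaccaro}), and we derive them from Lemma \ref{lem ranks}.

\begin{lemma}\label{lem projections}
$(1)$ If $P,Q\in\cM$ are projections with $\wh P\le\wh Q$, then $P\precsim Q$.
If $\wh P=\wh Q$, then $P$ and $Q$ are Murray--von Neumann equivalent.

$(2)$ Let $A,B\in\cM_+$ and $Y\in\cM$ satisfy $\|A\|\le1$, $\wh B\le\wh A$, and $YA=0$.
Then there is a projection $P\in\cM$ with $\wh P=\wh B$ and $YP=0$.

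$(3)$ If $P$ is a projection and $\wh P=\sum_{j=1}^k\wh{B_j}$ with $B_j\in\cM_+$, then there is a partition $P=\sum_jP_j$ with $\wh{P_j}=\wh{B_j}$.
\end{lemma}

\begin{proof}
Let $X\in M_k(\cA)$ be a positive contraction, and let $D\in\cA_+$ satisfy $d_\tau(X)\le d_\tau(D)+\eps$.
We claim that there is a row $W$ with entries in $\overline{D\cA}$ such that
\begin{equation}\label{eq row-comparison}
 W^*W\le X,\qquad\tau(X-W^*W)\le4\eps.
\end{equation}
By Lemma \ref{lem ranks}, there is a positive matrix $D'$ over $\cA$ with $2\eps\le d_\tau(D')\le3\eps$.
Then $X\precsim D\oplus D'$, so $(X-\eps/k)_+=Z^*Z$ with $ZZ^*\in\her(D\oplus D')$.
Let $W$ be the first row of $Z$.
The other rows contribute at most $d_\tau(D')$ to $\tau(Z^*Z)$, which proves the claim.

$(1)$ Lift $P,Q$ to positive contractions $P_n,Q_n$.
After applying the function $(2t-1)_+$, we may assume that $d_\tau(P_n)-\tau(P_n)$ and $d_\tau(Q_n)-\tau(Q_n)$ tend to zero along $\omega$, uniformly in $\tau$.
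Apply \eqref{eq row-comparison} to $P_n$ and $Q_n$ with suitable $\eps_n\to0$.
The resulting $W=(W_n)$ satisfies $W^*W=P$.
Also $QW=W$, because $\tau((I-Q_n)^2W_nW_n^*)\le d_\tau(Q_n)-\tau(Q_n)$.
If $\wh P=\wh Q$, then $\|Q-WW^*\|_2=0$.

$(2)$ Choose positive lifts $A_n,B_n$ with $\|A_n\|\le1$, and let $\eps>0$.
For $\omega$-most $n$ we have $\tau(B_n)\le d_\tau((A_n-\eps)_+)+2\eps$.
Take $X_n$ from Lemma \ref{lem ranks} for $B_n$, and apply \eqref{eq row-comparison} to $X_n$, $(A_n-\eps)_+$, and $2\eps$.
The positive contraction $E_n=W_nW_n^*\in\her((A_n-\eps)_+)$ satisfies
\begin{equation*}
 \tau(B_n)-9\eps\le\tau(E_n)\le d_\tau(E_n)\le\tau(B_n).
\end{equation*}
Hence $E=(E_n)$ satisfies $|\wh E-\wh B|\le9\eps$ and $\|E-E^2\|_2^2\le9\eps$.
Moreover $E=\min\{A/\eps,1\}E$, so $YE=0$.
Now apply the $\eps$-test.

$(3)$ Apply $(2)$ successively, with $A=P-P_1-\dots-P_{j-1}$ and $Y=I-A$.
\end{proof}

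\begin{lemma}\label{lem diagonal}
Let $P\in\cM$ be a projection.

$(1)$ For self-adjoint $X_0,\dots,X_s\in P\cM P$ and $\eps>0$, there are a partition $P=\sum_iP_i$ and real numbers $\lambda_{ti}$ with $|\lambda_{ti}|\le\|X_t\|$ such that
\begin{equation*}
 \Big\|X_0-\sum_i\lambda_{0i}P_i\Big\|_2<\eps,\qquad
 \Big\|\sum_iP_iX_tP_i-\sum_i\lambda_{ti}P_i\Big\|_2<\eps\quad(1\le t\le s).
\end{equation*}

$(2)$ For $X_1,\dots,X_s\in\cM$ and $k\ge1$, there is a partition $P=\sum_{j=1}^kE_j$ such that $\wh{E_jX_t}=\frac1k\wh{PX_t}$ for all $j,t$.
\end{lemma}

\begin{proof}
$(1)$ First consider a single element $H$, which we may assume to satisfy $0\le H\le P$.
Put $F_0=P$ and $F_i=\min\{(nH-i+1)_+,1\}$ for $1\le i\le n$.
Then $H=\frac1n\sum_{i=1}^nF_i$ and $F_{i-1}F_i=F_i$.
We construct projections $0=Q_{n+1}\le Q_n\le\dots\le Q_1$ with $\wh{Q_i}=\wh{F_i}$ and $F_{i-1}Q_i=Q_i$ for $i\le n$.
Given $Q_{i+1}$, we obtain $Q_i-Q_{i+1}$ from Lemma \ref{lem projections}(2) with
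\begin{equation*}
 A=B=F_i-Q_{i+1},\qquad Y=Q_{i+1}+(I-F_{i-1}).
\end{equation*}
The element $H'=\frac1n\sum_iQ_i$ has finite spectrum and satisfies $\wh{H'}=\wh H$ and $H'\le H+\frac1nP$.
Thus $H+\frac1nP-H'$ is positive, has norm at most $2$, and has trace at most $1/n$.
Hence $\|H-H'\|_2\to0$ as $n\to\infty$.

Apply this to $X_0$, then to the diagonal blocks of $X_1$ in the resulting partition, and so on.
Refining a partition preserves the earlier estimates, since taking the block diagonal is contractive for $\|\cdot\|_2$.

$(2)$ Apply $(1)$ to the real and imaginary parts of the elements $PX_tP$.
Split each $P_i$ into projections $P_{ij}$ with $\wh{P_{ij}}=\wh{P_i}/k$, and put $E_j=\sum_iP_{ij}$.
Since $E_j$ commutes with every $P_i$, the required equalities hold up to $4\eps$.
Now apply the $\eps$-test.
\end{proof}

The distribution of a self-adjoint element varies with the trace.
The next lemma cuts the element into pieces on which the distribution is constant.

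\begin{lemma}\label{lem constant}
Let $P\in\cM$ be a projection, and let $H,X_1,\dots,X_s\in P\cM P$ be self-adjoint with $\|H\|\le1$ and $\wh{X_t}\ge0$.
For $\eps>0$, there are a partition $P=\sum_{i,l}P_{il}$ and numbers $\lambda_i\in[-1,1]$ and $w_{il}\ge0$ such that, with $E_l=\sum_iP_{il}$ and $H'=\sum_{i,l}\lambda_iP_{il}$,
\begin{equation*}
 \wh{P_{il}}=w_{il}\wh{E_l},\qquad\|H-H'\|_2<\eps,\qquad\wh{EX_t}\ge-2\eps\quad(1\le t\le s)
\end{equation*}
whenever $E$ is a sum of some of the projections $E_l$.
\end{lemma}

\begin{proof}
Let $\mathcal C=\{\wh B\colon B\in\cM_+\}$.
Suppose that $g=(g_i)\in\mathcal C^n$ and $c\in\mathbb R^n$ satisfy $c\cdot g\ge0$.
We claim that $g$ is a finite sum
\begin{equation}\label{eq cone}
 g=\sum_lh_lv_l,\qquad h_l\in\mathcal C,\quad v_l\in\mathbb R_+^n,\quad c\cdot v_l\ge0.
\end{equation}
After rescaling, we may assume that $c_i\in\{0,\pm1\}$ and $\sum_ig_i\le1$.
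By Lemma \ref{lem projections}, there are orthogonal projections $G_i$ with $\wh{G_i}=g_i$, and there is $V$ with $V^*V=\sum_{c_j=-1}G_j$ and $VV^*\le\sum_{c_i=1}G_i$.
For $c_i=1$ and $c_j=-1$, take the vector $e_i+e_j$ with the trace function of $G_iVG_jV^*G_i$.
For $c_i\ge0$, take the vector $e_i$ with the trace function of $G_i(I-VV^*)G_i$.
This proves \eqref{eq cone}.
The claim extends to finitely many inequalities: if also $c'\cdot g\ge0$, apply it again to $(h_l)_l$ and the coefficients $(c'\cdot v_l)_l$.

Take $P_i$ and $\lambda_{ti}$, indexed by $i\ge1$, from Lemma \ref{lem diagonal}(1) with $X_0=H$, and put $\lambda_i=\lambda_{0i}$.
Apply the claim to $g_0=1$, $g_i=\wh{P_i}$, and the inequalities $\eps g_0+\sum_{i\ge1}\lambda_{ti}g_i\ge0$ for $1\le t\le s$.
Write $v_l=(v_{il})_{i\ge0}$, and split $P_i=\sum_lP_{il}$ with $\wh{P_{il}}=v_{il}h_l$.
The first two assertions follow.
If $E=\sum_{l\in L}E_l$, then $E$ commutes with every $P_i$, so
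\begin{equation*}
 \wh{EX_t}\ge\sum_{l\in L}\sum_{i\ge1}\lambda_{ti}v_{il}h_l-\eps\ge-\eps\sum_{l\in L}v_{0l}h_l-\eps\ge-2\eps.\qedhere
\end{equation*}
\end{proof}

We draw two consequences.
The grouping and Fourier transform in the second proof also appear, for a single trace, in \cite[Lemma 1.1]{Burg}.

\begin{lemma}\label{lem paving}
Let $P\in\cM$ be a projection, $H\in P\cM P$ a self-adjoint contraction, and $\gamma\ge0$.

$(1)$ If $X_1,\dots,X_s\in P\cM P$ are self-adjoint and $\wh{X_t}\ge0$, then there is a partition $P=E+F$ commuting with $H$ such that
\begin{equation*}
 \wh{E|H|}\ge\gamma\wh E,\qquad\wh{F|H|}\le\gamma\wh F,\qquad\wh{EX_t}\ge0,\qquad\wh{FX_t}\ge0.
\end{equation*}

$(2)$ If $|\wh H|\le\gamma\wh P$ and $T\in P\cM P$ satisfies $\wh T=0$, then for every $k\ge1$ there is a partition $P=\sum_{j=1}^kP_j$ such that $\wh{P_jT}=0$ and $\|P_jHP_j\|\le\gamma+2/k$.
\end{lemma}

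\begin{proof}
$(1)$ In Lemma \ref{lem constant}, let $E$ be the sum of those $E_l$ with $\sum_i|\lambda_i|w_{il}\ge\gamma$, and let $F=P-E$.
Since $\||H|-|H'|\|_2\le\|H-H'\|_2$, all conditions hold up to $2\eps$, and the $\eps$-test applies.

$(2)$ Apply Lemma \ref{lem constant} with $X_1=\gamma P-H$ and $X_2=\gamma P+H$, and discard the zero projections $E_l$.
Put $m_l=\sum_i\lambda_iw_{il}$.
Summing first over the $l$ with $m_l>\gamma$ and then over those with $m_l<-\gamma$, we get
\begin{equation}\label{eq excess}
 \sum_l(|m_l|-\gamma)_+\wh{E_l}\le6\eps.
\end{equation}
For each $l$, consider the decreasing step function on $[0,1]$ that takes the value $\lambda_i$ on an interval of length $w_{il}$.
Cut $[0,1]$ into $kn$ equal intervals, and let $\mu_{l,1}\ge\dots\ge\mu_{l,kn}$ be the means of the function on them.
Cutting the $P_{il}$ in the same proportions gives a partition $E_l=\sum_pF_{l,p}$ into $kn$ equivalent projections.
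For large $n$, the element $H''=\sum_{l,p}\mu_{l,p}F_{l,p}$ satisfies $\|H-H''\|_2<\eps$.
For $1\le r\le n$, put
\begin{equation*}
 G_{lr}=\sum_{a=0}^{k-1}F_{l,r+an},\qquad m_{lr}=\frac1k\sum_{a=0}^{k-1}\mu_{l,r+an}.
\end{equation*}
The numbers $m_{l1}\ge\dots\ge m_{ln}$ have mean $m_l$, and $m_{l1}-m_{ln}\le(\mu_{l,1}-\mu_{l,kn})/k$.
Thus $|m_{lr}-m_l|\le2/k$.

Identify $G_{lr}\cM G_{lr}$ with $M_k\otimes F_{l,r}\cM F_{l,r}$, so that $H''G_{lr}$ is a diagonal scalar matrix.
Let $f_j\in M_k$, $j\in\mathbb Z/k$, be the projections onto the Fourier basis.
By Lemma \ref{lem diagonal}(2), there is a partition $F_{l,r}=\sum_{a\in\mathbb Z/k}U_a$ that divides the trace of every matrix entry of $G_{lr}TG_{lr}$ equally.
The projections $P_j^{lr}=\sum_af_{j+a}\otimes U_a$ form a partition of $G_{lr}$, and
\begin{equation*}
 P_j^{lr}H''P_j^{lr}=m_{lr}P_j^{lr},\qquad\wh{P_j^{lr}T}=\tfrac1k\wh{G_{lr}T}.
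\end{equation*}
Put $P_j=\sum_{l,r}P_j^{lr}$.
Then $\wh{P_jT}=0$ and $\sum_jP_jH''P_j=\sum_{l,r}m_{lr}G_{lr}$.
By \eqref{eq excess}, $\sum_jP_jHP_j$ is within $\eps+\sqrt{6\eps}$, in $\|\cdot\|_2$, of an element of norm at most $\gamma+2/k$.
The $\eps$-test, with this element as a further unknown, completes the proof.
\end{proof}

If the real part of $T$ has large trace norm, then the matrix operations of \cite[Lemmas 2.1, 2.2, and 2.5]{CM} can be performed with norm control.

\begin{lemma}\label{lem large}
For $0<\gamma\le1$, there are $n$ and $C$, depending only on $\gamma$, with the following property.
Let $P\in\cM$ be a projection, and let $T\in P\cM P$ be a contraction with $\wh T=0$ and $\wh{|\re T|}\ge\gamma\wh P$.
Then there are a partition $P=\sum_{j=1}^nP_j$ and an invertible $S\in P\cM P$ with $\|S\|,\|S^{-1}\|\le C$ such that each $P_jS^{-1}TSP_j$ has zero trace function and is self-adjoint or skew-adjoint.
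\end{lemma}

\begin{proof}
Let $H=\re T$.
Both elements $(\pm H-\gamma/4)_+$ have trace at least $\gamma\wh P/4$.
Let $\varphi$ be a continuous real function equal to $0$ on $(-\infty,\gamma/8]$ and to $1$ on $[\gamma/4,\infty)$.
Lemma \ref{lem projections}(2) gives projections $E_\pm=\varphi(\pm H)E_\pm$ with $\wh{E_\pm}=\gamma\wh P/4$.
They are orthogonal subprojections of $P$, and $\pm E_\pm HE_\pm\ge\frac\gamma8E_\pm$.
Choose $U$ with $U^*U=E_-$ and $UU^*=E_+$.
By Lemma \ref{lem diagonal}(2), we may multiply $U$ on the left by a symmetry of $E_+\cM E_+$ to arrange that $\wh{UT}=\wh{U^*T}=0$.
Then $W=\frac12(E_+-E_-+U-U^*)$ is a partial isometry with $W^2=0$, and
\begin{equation*}
 \re\wh{WT}\ge2\beta\wh P,\qquad\beta=\gamma^2/64.
\end{equation*}
Let $Y=W^*WTWW^*$.
Since $\wh{WY}=\wh{WT}$, we have $\wh{|Y|}\ge2\beta\wh P$, so $(|Y|-\beta)_+$ has trace at least $\beta\wh P$.
Let $n=\lceil1/\beta\rceil$, and choose a projection $P_2$ with $\wh{P_2}=\wh P/n$ and $(\beta-|Y|)_+P_2=0$.
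Then $P_2\le WW^*$ and $P_2Y^*YP_2\ge\beta^2P_2$.
Hence $YP_2$ has a polar decomposition $V|YP_2|$ in $\cM$ with $V^*V=P_2$.
The projection $P_1=VV^*\le W^*W$ is orthogonal to $P_2$, and $P_1TP_2=YP_2$.

By Lemma \ref{lem projections}, $V$ extends to a system of matrix units with $V=e_{12}$.
This identifies $P\cM P$ with $M_n(\cN)$, where $\cN=P_1\cM P_1$, and $\|T_{12}^{-1}\|\le1/\beta$.
Let $G\in M_{n-1}(\cN)$ be the identity matrix with its first row replaced by $T_{12}^{-1}(1,1-T_{13},\dots,1-T_{1n})$.
The first row of $T'=(1\oplus G)^{-1}T(1\oplus G)$ is $(T_{11},1,\dots,1)$.
For $Z=\sum_{j\ge2}Z_je_{j1}$, the diagonal of $(1+Z)T'(1-Z)$ is
\begin{equation*}
 \Big(T'_{11}-\sum_{j\ge2}Z_j,\ T'_{22}+Z_2,\ \dots,\ T'_{nn}+Z_n\Big).
\end{equation*}
The element $D=\sum_jT'_{jj}$ satisfies $\wh D=0$.
Choose the $Z_j$ so that this diagonal is $(\re D,i\im D,0,\dots,0)$.
All norms are bounded in terms of $\gamma$.
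\end{proof}

A commutator identity in $\cM$ lifts to $\cA$ with an error that need not have small rank.
To correct this, we keep track of a cyclic element for one of the factors.
Fix $m\ge2$, a projection $P\in\cM$, and $T\in P\cM P$.
A pair $A,B\in P\cM P$ is \emph{admissible} for $T$ if there are $F\in P\cM P$ and a projection $E\le P$ such that
\begin{equation}\label{eq admissible}
 F=EF,\qquad\wh E\le\wh P/m,\qquad T-[A,B]\in\cM F,\qquad P\in\sum_{j\ge0}\cM FA^j,
\end{equation}
where the last sum is algebraic.
Let $\kappa_P(T)$ be the infimum of $\|A\|\|B\|$ over all admissible pairs.
We will use the identity
\begin{equation}\label{eq telescoping}
 XA^j=A^jX-\Big[A,\sum_{s=0}^{j-1}A^sXA^{j-1-s}\Big].
\end{equation}

\begin{proposition}\label{prop kappa}
There is a universal constant $K_0$, independent in particular of $m$, such that $\kappa_P(T)\le K_0\|T\|$ whenever $T\in P\cM P$ and $\wh T=0$.
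\end{proposition}

\begin{proof}
We first record three estimates.
Write $P\cM P=M_m(\cN)$, and take $A=\sum_je_{j,j+1}$ and $F=E=e_{11}$.
Then $P=\sum_{j<m}e_{j+1,1}FA^j$, so \eqref{eq telescoping} with $X=Te_{j+1,1}F$ gives
\begin{equation}\label{eq apriori}
 \kappa_P(T)\le m^2\|T\|.
\end{equation}
Conjugating $A$ and $B$ and replacing $F$ by $FS^{-1}$ gives
\begin{equation}\label{eq similarity}
 \kappa_P(STS^{-1})\le\|S\|^2\|S^{-1}\|^2\kappa_P(T).
\end{equation}
For a partition $P=\sum_jP_j$ with at most $n^2$ terms, we have
\begin{equation}\label{eq assembly}
 \kappa_P(T)\le8n\max_j\kappa_{P_j}(P_jTP_j)+4n^3\|T\|.
\end{equation}
To see this, follow \cite{JOS}.
Take admissible data $A_j,B_j,F_j,E_j$ for the diagonal blocks, scaled so that $\|A_j\|=1/4$ or $A_j=B_j=0$.
Choose distinct $z_j\in\{1,\dots,n\}+i\{1,\dots,n\}$ and put $A=\sum_j(A_j+z_jP_j)$, so that $\|A\|\le2n$.
For $j\ne k$, the map $X\mapsto[A,X]$ on $P_j\cM P_k$ has an inverse of norm at most $2$.
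Thus the off-diagonal part of $T$ equals $[A,B']$ with $\|B'\|\le2n^2\|T\|$.
The pair $A$, $B'+\sum_jB_j$ is admissible, with $F=\sum_jF_j$ and $E=\sum_jE_j$, because $P_jFA^s=F_j(A_j+z_jP_j)^s$.
This proves \eqref{eq assembly}.

Let $L$ be the supremum of $\kappa_P(T)$ over all $P$ and all contractions $T\in P\cM P$ with $\wh T=0$.
Let $L'$ be the same supremum over self-adjoint $T$.
Both are finite by \eqref{eq apriori}, and $\kappa_P(\lambda T)=|\lambda|\kappa_P(T)$.
Lemma \ref{lem paving}(2) with $H=T$, $\gamma=0$, and $k=32^2$, combined with \eqref{eq assembly}, gives $L'\le L'/2+4\cdot32^3$.
Hence $L'\le8\cdot32^3$.

Now let $n=200$ and $\gamma=n^{-2}$.
By Lemma \ref{lem large}, \eqref{eq similarity}, \eqref{eq assembly}, and the bound on $L'$, there is a universal $C_0$ such that $\kappa_P(T)\le C_0$ whenever $T$ or $iT$ satisfies the hypotheses of Lemma \ref{lem large}.

Let $T\in P\cM P$ be any contraction with $\wh T=0$.
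Apply Lemma \ref{lem paving}(1) to $\re T$, with $\pm\re T$ and $\pm\im T$ as the elements $X_t$.
We obtain $P=E_1+P'$ such that $\kappa_{E_1}(E_1TE_1)\le C_0$, and such that the real and imaginary parts $H_1,H_2$ of $P'TP'$ satisfy $\wh{H_1}=\wh{H_2}=0$ and $\wh{|H_1|}\le\gamma\wh{P'}$.
Apply the same lemma to $H_2$, with the elements $\pm H_1$, $\pm H_2$, and $\gamma P'-|H_1|$.
We obtain $P'=E_2+P''$ such that $\kappa_{E_2}(E_2TE_2)\le C_0$, $\wh{P''T}=0$, and the positive contraction
\begin{equation*}
 D=\tfrac12P''(|H_1|+|H_2|)P''
\end{equation*}
satisfies $\wh D\le\gamma\wh{P''}$.
By Lemma \ref{lem paving}(2), there is a partition $P''=\sum_{j=1}^{n^2}P_j$ with $\wh{P_jT}=0$ and $\|P_jDP_j\|\le3/n^2$.
Since $\pm P_jH_iP_j\le2P_jDP_j$ for $i=1,2$, we have $\|P_jTP_j\|\le12/n^2$.
The partition of $P$ has $n^2+2\le201^2$ terms, so \eqref{eq assembly} yields
\begin{equation*}
 L\le8\cdot201\Big(C_0+\frac{12L}{200^2}\Big)+4\cdot201^3\le\frac L2+1608\,C_0+4\cdot201^3.
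\end{equation*}
Since $L$ is finite, this gives a universal bound for $L$.
\end{proof}

We now return to $\cA$ and complete the first part of the argument.

\begin{proposition}\label{prop rank}
For every $\delta>0$, there is $\eta>0$ with the following property.
Let $Q,T\in\cA$ be contractions with $Q\ge0$, $\rk(Q-Q^2)<\eta$, and $|\tau(QTQ)|<\eta$ for all $\tau$.
Then there are $A,B\in\her(Q)$ such that
\begin{equation*}
 \|A\|\le1,\qquad\|B\|\le K_0+2,\qquad\rk(QTQ-[A,B])<\delta.
\end{equation*}
\end{proposition}

\begin{proof}
Otherwise there are counterexamples $Q_n,T_n$ for $\eta=1/n$.
They define a projection $Q\in\cM$ and a contraction $T\in\cM$ with $\wh{QTQ}=0$.
Take $m\ge2$ with $1/m<\delta$.
By Proposition \ref{prop kappa}, there are $A,B,E,F$ as in \eqref{eq admissible} for $QTQ$, with $\|A\|\le1$ and $\|B\|\le K_0+1$.
Write
\begin{equation*}
 QTQ=[A,B]+YF,\qquad Q=\sum_{j=0}^kY_jFA^j,\qquad Y,Y_j\in Q\cM Q.
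\end{equation*}
Lift all these elements to sequences in $\cB_n=\her(Q_n)$ without increasing norms, with $E_n\ge0$.
All limits below are along $\omega$.
Replacing $F_n$ by $(2E_n-1)_+F_n$, we may assume that $\lim\rk F_n\le1/m$.
Put
\begin{equation*}
 G_n=\sum_{j=0}^kY_{j,n}F_nA_n^j,\quad J_n=G_n-Q_n,\quad R_n=Q_nT_nQ_n-[A_n,B_n]-Y_nF_n.
\end{equation*}
The sequences $(J_n)$ and $(R_n)$ represent $0$.
By functional calculus and Chebyshev's inequality, we can write $J_n=J_n'+J_n''$ and $R_n=R_n'+R_n''$ in $\cB_n$ so that $\|J_n'\|$, $\|R_n'\|$, $\rk J_n''$, and $\rk R_n''$ tend to zero.
For $\omega$-most $n$, let $D_n=R_n'(I+J_n')^{-1}\in\cB_n$.
Then $\|D_n\|\to0$ and
\begin{equation*}
 R_n'=D_nG_n+D_n(I-Q_n)-D_nJ_n''.
\end{equation*}
The last two terms have ranks at most $\rk(Q_n-Q_n^2)$ and $\rk J_n''$.
By \eqref{eq telescoping}, $D_nG_n\in[A_n,B_n']+\cA F_n$ for some $B_n'\in\cB_n$ with $\|B_n'\|\to0$.
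Therefore
\begin{equation*}
 \lim\rk\big(Q_nT_nQ_n-[A_n,B_n+B_n']\big)\le\lim\rk F_n<\delta,
\end{equation*}
which contradicts the choice of $Q_n$ and $T_n$.
\end{proof}

Three more lemmas are needed to remove the error.
The first factors elements of small rank exactly through a prescribed right ideal.

\begin{lemma}\label{lem factor}
Let $X_1,\dots,X_s\in\cA$ and $D\in\cA_+$ satisfy $2\sum_id_\tau(X_i)<d_\tau(D)$ for all $\tau$.
Then there are $R\in\overline{D\cA}$ and $Y_i\in\cA$ such that
\begin{equation*}
 R^*R=\Big(\sum_iX_i^*X_i\Big)^{1/2},\qquad X_i=Y_iR,\qquad\|Y_i\|\le\|R\|.
\end{equation*}
\end{lemma}

\begin{proof}
Let $S=(\sum_iX_i^*X_i)^{1/2}$, and assume after scaling that $\|S\|\le1$.
The intervals $U_n=(2^{-n},2^{2-n})$, $n\ge1$, cover $(0,1]$, and no point lies in more than two of them.
Choose $\varphi_n,\psi_n\in C_c(U_n)$ with values in $[0,1]$ such that $\sum_n\varphi_n=1$ on $(0,1]$ and $\psi_n\varphi_n=\varphi_n$.
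Then $\sum_nd_\tau(\psi_n(S))\le2d_\tau(S)<d_\tau(D)$.
Starting from $D_0=D$, choose
\begin{equation*}
 Z_n\in\overline{D_{n-1}\cA}\quad\text{with}\quad Z_n^*Z_n=(2\psi_n(S)-1)_+,\qquad D_n=(I-Z_nZ_n^*)D_{n-1}.
\end{equation*}
This is possible by strict comparison, since
\begin{equation*}
 d_\tau(D_{n-1})\ge d_\tau(D)-\sum_{k<n}d_\tau(\psi_k(S))>d_\tau(\psi_n(S)).
\end{equation*}
Put $R_n=Z_n(S\varphi_n(S))^{1/2}$.
Then $R_n^*R_n=S\varphi_n(S)$ and $R_n^*D_n=0$.
The right ideals $\overline{D_n\cA}$ decrease, so $R_n^*R_k=0$ for $k>n$.
Hence $R=\sum_nR_n$ converges in $\overline{D\cA}$, and $R^*R=S$.
For continuous $f$ we have $\|X_if(S)R^*\|\le\|S^{3/2}f(S)\|$.
Thus $Y_i=\lim_{\eps\downarrow0}X_i(S+\eps)^{-1}R^*$ exists and has the stated properties.
\end{proof}

The second lemma takes the place of \cite[Lemma 2.2]{CM} when there are no projections.

\begin{lemma}\label{lem normal-form}
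Let $T\in\cA$ satisfy $\|T\|=1$ and $\tau(T)=0$ for all $\tau$.
Then there are an invertible $S$ with $\|S\|,\|S^{-1}\|\le22$, a contraction $V$ with $V^2=0$, and a nonzero hereditary subalgebra $\cE$ such that
\begin{equation*}
 EVV^*=E,\qquad ES^{-1}TS=EV\qquad(E\in\cE).
\end{equation*}
\end{lemma}

\begin{proof}
Represent $\cA$ irreducibly.
One of $\re T$ and $\im T$ has norm at least $1/2$.
Since it has trace zero, its spectrum has diameter at least $1/2$.
Taking the normalized sum and difference of orthogonal approximate eigenvectors for the two endpoints, in a suitable order, we find orthonormal $\xi,\eta$ with $|\langle T\xi,\eta\rangle|>1/5$.
By Kadison's transitivity theorem and functional calculus, there are positive contractions $A,B,B'\in\cA$ with $A\eta=\eta$, $B\xi=\xi$, $B'B=B$, and $AB'=0$.
Put
\begin{equation*}
 Z=ATB,\qquad G=(ZZ^*-\tfrac1{25})_+,\qquad W=BZ^*\max\{ZZ^*,\tfrac1{25}\}^{-1}A.
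\end{equation*}
Then $\|W\|\le5$, $B'W=W$, and $GATW=GA\ne0$.
Hence every $E$ in $\mathcal D=\her(AG^2A)$ satisfies $ETW=E$ and $EB'=0$.
Since $\mathcal D$ is noncommutative, it contains a square-zero element $V_0$ of norm one.
Let $V=V_0\max\{|V_0|,\frac12\}^{-1}\in\mathcal D$ and $\cE=\her((|V_0^*|-\frac12)_+)\subseteq\mathcal D$.
Then $V^2=0$, and $EVV^*=E$ and $EV^*=0$ for $E\in\cE$.

The elements $X=W(V-T(I-B'))$ and $Y=V^*TB'$ have square zero and norms at most $10$ and $1$.
Let $S=(I+X)(I-Y)$.
For $E\in\cE$ we have $EX=EY=0$, so $ES^{-1}=E$, and
\begin{equation*}
 ETS=(ETB'+EV)(I-Y)=EV.\qedhere
\end{equation*}
\end{proof}

The third lemma is a variant of Rosenblum's theorem \cite{Rosenblum}.

\begin{lemma}\label{lem rosenblum}
For $L\ge1$, there is $C_L$ with the following property.
Let $N\in\cA$ be a normal contraction, and let $\varphi$ be a real $L$-Lipschitz function on its spectrum.
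Suppose that $\varphi(N)X=0$ and $X\varphi(N)=X$, and that $A$ commutes with $N$ and satisfies $\|A\|\le1/(8L)$.
Then $X=[N+A,B]$ for some $B\in\cA$ with $\|B\|\le C_L\|X\|$.
\end{lemma}

\begin{proof}
Cover $\varphi^{-1}(1)$ by open discs of radius $1/(4L)$ with centers $z_k\in\varphi^{-1}(1)$, the number of discs being bounded in terms of $L$.
Choose continuous functions $0\le\psi_k\le1$ supported in these discs, with sum $1$ on $\varphi^{-1}(1)$.
Then $X=\sum_kX\psi_k(N)$, and $X\psi_k(N)$ lies in the Banach space
\begin{equation*}
 \mathcal Y_k=\{Y\in\overline{\cA\psi_k(N)}\colon\varphi(N)Y=0\}.
\end{equation*}
This space is invariant under left and right multiplication by $A$ and by functions of $N$.
Since $|z-z_k|\ge1/L$ on $\varphi^{-1}(0)$, left multiplication by $N-z_k$ has an inverse of norm at most $L$ on $\mathcal Y_k$.
Right multiplication by $N-z_k$ and the map $[A,\cdot\,]$ each have norm at most $1/(4L)$ there.
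Hence $[N+A,\cdot\,]$ has an inverse of norm at most $2L$ on $\mathcal Y_k$.
Summing over $k$ gives $B$.
\end{proof}

We are now ready for the main theorem.

\begin{proof}[Proof of Theorem \ref{thm main}]
If $\cA$ is finite-dimensional, the statement is the main theorem of \cite{SWZ}.
So let $\cA$ be infinite-dimensional and $T\ne0$.
We write $O(1)$ for a quantity bounded by a universal constant, and $O(\eta)$ for $O(1)\eta$.
By scaling and Lemma \ref{lem normal-form}, we may assume that $\|T\|=O(1)$ and
\begin{equation}\label{eq row}
 ET=EV,\qquad EVV^*=E,\qquad EV^*=VE=0\qquad(E\in\cE).
\end{equation}
It suffices to write $T$ as a commutator of elements of norm $O(1)$.
The map $\theta(E)=V^*EV$ is a $*$-homomorphism on $\cE$ whose range is orthogonal to $\cE$.

\smallskip
\noindent\emph{Step 1. A normal element.}
Choose nonzero positive contractions $D_0,D_1\in\cE$ with $D_1D_0=D_0$, and $\mu>0$ with $40\mu\le\tau(D_0)$ for all $\tau$.
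By Lemma \ref{lem projections}, there is a projection $P\in\cM$ with $\wh P=40\mu$ and $D_1P=P$, and $P\cM P$ contains a unital copy of $M_{40}$.
This copy lies in the image of $\ell^\infty(\cE)$.
The cone over $M_{40}$ is projective \cite{Loring}, so evaluation at $1$ lifts to $\ell^\infty(\cE)$.
Consequently, for any $\eta>0$, there is a $*$-homomorphism
\begin{equation*}
 \pi\colon C_0(0,1]\otimes M_{10}\otimes M_4\to\cE
\end{equation*}
such that the measures defined by $\int f\,d\nu_\tau=\tau(\pi(f\otimes e))$, with $e$ a minimal projection, satisfy
\begin{equation}\label{eq measure}
 \nu_\tau([\tfrac1{11},\tfrac{10}{11}])<\eta,\qquad|\nu_\tau([\tfrac1{11},1])-\mu|<\eta.
\end{equation}
We will fix $\eta$ in Step 2.
Neither $\mu$ nor $\eta$ will enter a norm estimate.

For $f\in C_0(0,1]$, $0\le i,j\le9$, and $1\le\alpha,\beta\le4$, write
\begin{equation*}
 f_{ij}^{\alpha\beta}=\pi(f\otimes e_{ij}\otimes e_{\alpha\beta}),\qquad f_{ij}=\sum_\alpha f_{ij}^{\alpha\alpha},\qquad f_i=f_{ii}.
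\end{equation*}
Let $\Lambda=\{1,\dots,9\}$, $\Delta=\{1,2\}\times\{1,2,3,4\}$, and $\Gamma=\Lambda\cup\Delta$.
For $s=(i,\alpha)\in\Delta$ and $j\in\{0,1\}$, write
\begin{equation*}
 f_s=\theta(f_{ii}^{\alpha\alpha}),\qquad f_{js}=f_{ji}^{1\alpha}V.
\end{equation*}
For real functions $f,f'$, we have $f_{js}f'_s=(ff')_{js}$ and $f_{js}^*f'_{js}=(ff')_s$.
The maps $f\mapsto f_s$, $s\in\Gamma\cup\{0\}$, are $*$-homomorphisms with mutually orthogonal ranges.
For $\Omega\subseteq\Gamma$, put $f_\Omega=\sum_{s\in\Omega}f_s$.

For $1\le l\le9$, let $h^{(l)}(t)=\min\{(11t-l)_+,1\}$, so that $h^{(k)}h^{(l)}=h^{(l)}$ when $k<l$.
We abbreviate
\begin{equation*}
 a=h^{(1)},\quad b=h^{(3)},\quad c=h^{(5)},\quad u=h^{(7)},\quad v=h^{(8)},\quad w=h^{(9)}.
\end{equation*}
Let $\zeta_s$, $s\in\Gamma$, be the seventeenth roots of unity, and define the normal contraction
\begin{equation*}
 N=\sum_{s\in\Gamma}\zeta_sg_s,\qquad g=\tfrac15\big(h^{(2)}+\dots+h^{(6)}\big).
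\end{equation*}
For $s\in\Gamma$ and $2\le l\le6$, we have $h_s^{(l)}=\varphi(N)$, where $\varphi(t\zeta_s)=\min\{(5t-l+2)_+,1\}$ and $\varphi$ vanishes on the other segments $[0,\zeta_{s'}]$.
These functions are $L$-Lipschitz for a universal $L$.

Let $H$ be one of these elements $h_s^{(l)}$.
We say that $X$ is \emph{separated} by $H$ if either $HX=0$ and $XH=X$, or $HX=X$ and $XH=0$.
Such an $X$ has trace zero, and Lemma \ref{lem rosenblum} applies to it with $\varphi$ or $1-\varphi$.
Write $X\equiv Y$ if $X-Y$ is a sum of $O(1)$ separated elements of norm $O(1)$.
This relation is preserved under left multiplication by $I-b_\Lambda$.

\smallskip
\noindent\emph{Step 2. Collecting the error.}
Put
\begin{equation*}
 Q=I-a_\Gamma,\qquad Z=\sum_{s\in\Delta}w_{0s}Tw_{0s}^*\in\her(w_{00}^{11}).
\end{equation*}
Then $QZQ=Z$, $\rk Z\le\mu+\eta$, and $\rk(Q-Q^2)=O(\eta)$.
By \eqref{eq row}, $\tau(a_\Lambda T)=\tau(Va_\Lambda)=0$.
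Since $\tau(T)=0$ as well,
\begin{equation*}
 \tau(Q(T+Z)Q)=\tau\big(T(Q^2+w_\Delta^2+a_\Lambda-I)\big)=O(\eta)
\end{equation*}
by \eqref{eq measure}.
For small $\eta$, Proposition \ref{prop rank}, applied to a universal multiple of $T+Z$, gives $A_0,B_0\in\her(Q)$ of norm $O(1)$ such that
\begin{equation*}
 \rk(QTQ+Z-[A_0,B_0])<\mu/4.
\end{equation*}
Let $J=(a-c)_\Lambda+(a-w)_\Delta$, so that $I-c_\Lambda=Q+w_\Delta+J$, and put
\begin{equation*}
 F=QTQ-[A_0,B_0]+(a-w)_\Gamma TQ+TJ.
\end{equation*}
Then $\rk F\le5\mu/4+O(\eta)$ and $Fh_\Lambda^{(6)}=0$.
The elements $w_sTQ$ and $(I-a_s)Tw_s$ are separated by $h_s^{(2)}$, so
\begin{equation}\label{eq first}
 T(I-c_\Lambda)=[A_0,B_0]+F+w_\Gamma TQ+Tw_\Delta\equiv[A_0,B_0]+F+\sum_{s\in\Delta}a_sTw_s.
\end{equation}

The element $D=\sum_{\alpha=2}^4w_{11}^{\alpha\alpha}$ satisfies $d_\tau(D)\ge3\mu-6\eta$, while $\rk((a-w)_s)\le\eta$ for $s\in\Delta$.
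Fix $\eta$ so small that, in addition, Lemma \ref{lem factor} applies to $D$ and the nine elements $F$ and $(a-w)_s$, $s\in\Delta$.
We obtain $R_0\in\overline{D\cA}$ of norm $O(1)$ with $R_0h_\Lambda^{(6)}=0$, such that each of the nine elements has the form $YR_0$ with $\|Y\|=O(1)$.
Define
\begin{equation*}
 G=R_0+\sum_{s\in\Delta}w_{1s},\qquad\text{so that}\qquad v_1G=G,\quad Gh_\Lambda^{(6)}=0.
\end{equation*}
Call $X$ \emph{removable} if $X\equiv YG$ for some $Y$ of norm $O(1)$.
We claim that, when $\|Y\|=O(1)$ and $s\in\Delta$,
\begin{equation}\label{eq removable}
 YR_0,\quad a_sYw_s,\quad a_sYa_s\quad\text{are removable}.
\end{equation}
For the first element, use $R_0=\sum_{\alpha=2}^4v_{11}^{\alpha\alpha}G$.
For the second, note that $v_{1s}^*R_0=0$, so
\begin{equation*}
 a_sYv_{1s}^*G=a_sYw_s+\sum_{s'\in\Delta\setminus\{s\}}a_sYv_{1s}^*w_{1s'},
\end{equation*}
and the term indexed by $s'$ is separated by $h_{s'}^{(2)}$.
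The third element is $a_sYw_s+a_sY(a-w)_s$.
This proves \eqref{eq removable}.
In particular, $T(I-c_\Lambda)-[A_0,B_0]$ is removable by \eqref{eq first}.

\smallskip
\noindent\emph{Step 3. Inserting $G$ into two rows of $T$.}
From now on, $i$ ranges over $\{1,2\}$, and $j,k$ range over $\{3,\dots,9\}$.
Put
\begin{equation*}
 R_i=u_{i1}G+\sum_ju_{ij},\qquad R=R_1+R_2.
\end{equation*}
Each $R_i$ is separated by $h_i^{(6)}$.
Fix a universal $0<\eps\le1$ with $\eps\|R\|\le1/2$, and let
\begin{equation*}
 X=\eps V^*R,\qquad T_1=(I+X)^{-1}T(I+X)=T+TX-XT_1.
\end{equation*}
By \eqref{eq row},
\begin{equation}\label{eq new-row}
 ET_1=E(V+\eps R)\qquad(E\in\cE).
\end{equation}
For $s\in\Lambda$, the element $b_sV$ is separated by $h_s^{(2)}$.
Hence $b_\Lambda T_1=b_\Lambda V+\eps R\equiv0$.
Moreover, $(I-b_\Lambda)Tc_s$ is separated by $h_s^{(4)}$ for $s\in\Lambda$, and $(I-b_\Lambda)TV^*u_{ij}$ is separated by $h_j^{(4)}$.
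It follows that
\begin{equation*}
 T_1\equiv(I-b_\Lambda)\big(T(I-c_\Lambda)+\eps TV^*(u_{11}+u_{21})G-XT_1\big).
\end{equation*}
We have $X=c_\Delta X$, and $c_sXT_1(I-a_s)$ is separated by $h_s^{(2)}$.
Thus $XT_1\equiv\sum_{s\in\Delta}a_s(c_sXT_1)a_s$, which is removable by \eqref{eq removable}.
Since $b_\Lambda Q=0$, we conclude that
\begin{equation}\label{eq second}
 T_1\equiv[A_0,B_0]+(I-b_\Lambda)Y_0G
\end{equation}
for some $Y_0$ of norm $O(1)$.

\smallskip
\noindent\emph{Step 4. Removing the error.}
Let $\cB=\her(v_1)$.
For $B\in\cB$ and $p,q\in\Lambda$, write $B_{[pq]}=u_{p1}Bu_{1q}$.
Since $u_1$ acts as a unit on $\cB$, this defines a $*$-homomorphism from $M_9(\cB)$ to $\cE$, and $\tau(B_{[pp]})=\tau(B)$.
Let $C_1=I-\theta(a_1)$ and $C_2=\theta(a_1)$, so that
\begin{equation*}
 C_1+C_2=I,\qquad c_iVC_i=0,\qquad h_{(i,\alpha)}^{(2)}C_i=0\quad(1\le\alpha\le4).
\end{equation*}
For elements $Z_{ji}\in\cB$ of norm $O(1)$, to be chosen below, put
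\begin{equation*}
 U_i=-C_i(I-b_\Lambda)Y_0v_{1i},\qquad Y_i=\frac1\eps\Big(U_i+\sum_j(Z_{ji})_{[ji]}\Big),\qquad Y=Y_1+Y_2.
\end{equation*}
Then $h_\Lambda^{(4)}U_i=0$ and
\begin{equation}\label{eq supports}
 h_i^{(6)}Y=0,\qquad Y_ih_i^{(6)}=Y_i,\qquad c_iVY_i=0,\qquad h_{(i,\alpha)}^{(2)}Y_i=0.
\end{equation}
In particular, $Y^2=0$.
Consider
\begin{equation*}
 T_2=(I+Y)T_1(I-Y)=T_1+\sum_i\big(Y_iT_1-T_1Y_i-YT_1Y_i\big).
\end{equation*}
The elements $YT_1Y_i$ and $(I-c_i)T_1Y_i$ are separated by $h_i^{(6)}$.
By \eqref{eq new-row} and \eqref{eq supports},
\begin{equation*}
 c_iT_1Y_i=\eps R_iY_i,\qquad Y_iT_1=\eps Y_iR_i+\sum_\alpha Y_iVc_{(i,\alpha)},
\end{equation*}
and $Y_iVc_{(i,\alpha)}$ is separated by $h_{(i,\alpha)}^{(2)}$.
Therefore
\begin{equation}\label{eq linear}
 T_2\equiv T_1+\eps\sum_i(Y_iR_i-R_iY_i).
\end{equation}

In the expansion of $\eps Y_iR_i$, the terms $U_iu_{ij}$, $(Z_{ji})_{[ji]}u_{i1}G$, and $(Z_{ji})_{[jk]}$ with $k\ne j$ are all separated by $h_j^{(6)}$.
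Since $v_{1i}u_{i1}G=G$, we get
\begin{equation*}
 \eps\sum_iY_iR_i\equiv-(I-b_\Lambda)Y_0G+\sum_j(Z_{j1}+Z_{j2})_{[jj]}.
\end{equation*}
On the other hand, $u_{ij}U_i=0$ and $Gu_{j1}=0$, so
\begin{equation*}
 \eps R_iY_i=\Big(W_i+\sum_jZ_{ji}\Big)_{[ii]},\qquad\text{where}\quad W_i=GU_iu_{i1}\in v_1\cA v_1\subseteq\cB.
\end{equation*}
The elements $W_i$ have norm $O(1)$ and do not depend on the $Z_{ji}$.
Together with \eqref{eq second} and \eqref{eq linear}, this gives
\begin{equation}\label{eq final}
 T_2\equiv[A_0,B_0]+\sum_j(Z_{j1}+Z_{j2})_{[jj]}-\sum_i\Big(W_i+\sum_jZ_{ji}\Big)_{[ii]}.
\end{equation}

Since $T_2$ is similar to $T$, taking traces in \eqref{eq final} shows that $\tau(W_1+W_2)=0$ for all $\tau$.
By Lemma \ref{lem seven}, there are $A_j,B_j\in\cB$ of norm $O(1)$ with
\begin{equation*}
 -(W_1+W_2)=\sum_{j=3}^9[A_j,B_j].
\end{equation*}
Choose $Z_{32}=-W_2$, $Z_{j2}=0$ for $j>3$, and $Z_{j1}=[A_j,B_j]-Z_{j2}$.
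Then the last sum in \eqref{eq final} vanishes.
The algebras $\her(Q)$ and $\cB_{[jj]}$ are mutually orthogonal, so
\begin{equation*}
 T_2\equiv[A,B],\qquad A=A_0+\sum_j(A_j)_{[jj]},\quad B=B_0+\sum_j(B_j)_{[jj]}.
\end{equation*}
On either side, $N$ acts as $0$ on $\her(Q)$ and as $\zeta_j$ on $\cB_{[jj]}$.
Hence $A$ and $B$ commute with $N$.
Rescale them so that $\|A\|\le1/(8L)$ and $\|B\|=O(1)$.
By Lemma \ref{lem rosenblum}, $T_2-[A,B]=[N+A,B']$ with $\|B'\|=O(1)$.
Thus
\begin{equation*}
 T_2=[N+A,B+B'].
\end{equation*}
Finally, $I+X$, $I+Y$, and their inverses have norm $O(1)$.
Undoing these two similarities expresses $T$ as a commutator of elements of norm $O(1)$.
\end{proof}

It remains to check that Theorem \ref{thm main} covers the real rank zero case.

\begin{proof}[Proof of Theorem \ref{thm rr0}]
We may assume that $\cA$ is infinite-dimensional, and we verify strict comparison by a standard argument.
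By Riesz decomposition \cite[Corollary 1.3]{Zhang90}, every projection in $M_k(\cA)$ is equivalent to a direct sum of projections of $\cA$.
If all its traces are smaller than $1$, comparison in $\cA$ lets us place these summands orthogonally in $\cA$, one after another.
So comparison holds between any two such projections.

Let $P,Q\in M_k(\cA)$ be projections with $\tau(P)<\tau(Q)$ for all $\tau$.
Choose $\delta>0$ with $\tau(P)+2\delta<\tau(Q)$ for all $\tau$, and a power of two $n>k$.
By Zhang's halving theorem \cite{Zhang91}, we can write $P\sim P_1^{\oplus n}\oplus P_2$ and $Q\sim Q_1^{\oplus n}\oplus Q_2$, where $P_2$ and $Q_2$ have all traces smaller than $\delta/n$.
Then $\tau(P_1\oplus P_2)<\tau(Q_1)<1$, and hence
\begin{equation*}
 P\precsim(P_1\oplus P_2)^{\oplus n}\precsim Q_1^{\oplus n}\precsim Q.
\end{equation*}

Now let $A,B\in M_k(\cA)_+$ satisfy $d_\tau(A)<d_\tau(B)$ for all $\tau$.
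Their hereditary subalgebras have increasing approximate units of projections $(E_r)$ and $(F_l)$.
For each $r$, compactness of $\cT(\cA)$ gives $l$ with $\tau(E_r)<\tau(F_l)$ for all $\tau$.
Thus $E_rAE_r\precsim E_r\precsim F_l\precsim B$.
Letting $r\to\infty$ gives $A\precsim B$, and Theorem \ref{thm main} applies.
\end{proof}

\end{document}
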